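\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\let\epsilon=\varepsilon
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{corr}[prop]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fm}{\mathfrak{m}}

\title{The Cost of Control for Schr\"odinger Equation on Tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On $\T^d=\R^d/\Z^d$, $d\geq2$, we show that the observability constant of the free Schr\"odinger equation from a ball of radius $\epsilon$ in time $T$ is $\exp(\epsilon^{2-d+o(1)}/T)$ as $\epsilon\to0$, uniformly for $0<T\leq1$. For $d\geq3$ the exponent is determined up to a power of $\log\epsilon^{-1}$. For $d=2$ and fixed $T$ we find the asymptotics of the double logarithm of the constant.
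\end{abstract}

\maketitle

\section{Introduction}

We use the determinant method of Bombieri--Pila \cite{BP} and Heath-Brown \cite{HB}, with an idea of Binyamini--Cluckers--Kato \cite{BCK}, to find how the observability constant on $\T^d$ depends on the time and on the radius of the ball. Throughout, $d\geq2$, and $C,c$ are positive constants depending only on $d$ unless stated otherwise. For $K\geq16$ we write
$$\Phi(K)=\exp\frac{C\log K}{\log\log K}\quad(d=2),\qquad\Phi(K)=(\log K)^C\quad(d\geq3),$$
where $C$ may change between occurrences. For a polynomial $P=\sum p_\alpha(x/L)^\alpha$ we put $\|P\|_L=\sum|p_\alpha|$.

\begin{thm}[Interpolation Estimate]\label{thm1}
Let $L\geq16$, $16\leq K\leq L^{d/(d-1)}$ and $E=\Phi(K)K^{-1/d}L$. For every $k\in\Z^d$ there is a polynomial $P$ with $\deg P\leq E$, $\|P\|_L\leq e^E$ and $P(0)=1$, which vanishes at every $m\in\Z^d\setminus\{0\}$ such that
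$$|m|_\infty\leq L,\qquad\big||k+m|^2-|k|^2\big|\leq L^2/K.$$
\end{thm}

Let $\Omega_\epsilon=B(0,\epsilon)\subset\T^d$, and let $\cC(T,\epsilon)$ be the least constant such that
$$\|u_0\|_{L^2(\T^d)}^2\leq\cC(T,\epsilon)\int_0^T\|e^{it\Delta}u_0\|_{L^2(\Omega_\epsilon)}^2dt\qquad\text{for all }u_0\in L^2(\T^d).$$
Theorem \ref{thm1} yields the upper bound in our main result.

\begin{thm}\label{thm2}
There is $\epsilon_0=\epsilon_0(d)>0$ such that for $0<\epsilon\leq\epsilon_0$ and $0<T\leq1$,
$$c\,\frac{\epsilon^{2-d}}{T}\leq\log\cC(T,\epsilon)\leq\Phi(\epsilon^{-1})\,\frac{\epsilon^{2-d}}{T}.$$
\end{thm}

In dimension two a factor of the form $\Phi$ is necessary.

\begin{thm}\label{thm3}
Let $d=2$. For every fixed $T>0$, as $\epsilon\to0$,
$$\log\log\cC(T,\epsilon)=(\log4+o(1))\frac{\log\epsilon^{-1}}{\log\log\epsilon^{-1}}.$$
\end{thm}

The method also applies to single eigenfunctions.

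\begin{thm}\label{thm4}
Let $u\neq0$ satisfy $-\Delta u=4\pi^2\lambda^2u$ on $\T^d$, with $\lambda\geq16$.

{\rm(a)} If $d\geq3$, the vanishing order of $u$ at any point is at most $\lambda^{\frac{d-2}{d-1}}(\log\lambda)^C$.

{\rm(b)} If $d\geq4$, $\eta>0$, $\epsilon\leq\epsilon_0(d,\eta)$ and $\lambda\geq\lambda_0(d,\eta,\epsilon)$, then
$$\|u\|_{L^2(\T^d)}^2\leq\exp(\epsilon^{3-d-\eta})\|u\|_{L^2(\Omega_\epsilon)}^2.$$
\end{thm}

\subsection{Historical Remark}
Under the geometric control condition, observability is due to Lebeau \cite{Le}, and the bound $e^{C/T}$ for the constant to Miller \cite{Mi}. On tori every nonempty open set is observable, by Jaffard \cite{Ja}, Haraux \cite{Ha} and Komornik \cite{Ko}. Potentials are treated in \cite{BZ,BBZ,AM}.

Tao \cite{Tao} proved the upper bound of Theorem \ref{thm2} for $d=2$ and $T=\frac1{2\pi}$, the period of the flow, and expected it to hold for all times. Theorem \ref{thm2} confirms this, and Theorem \ref{thm3} gives the optimal constant in his double exponential. For small $T$, the best previous bound we know is that of Le Balc'h--Yu \cite{LY}, a tower of $d$ exponentials in $(T\epsilon)^{-C}$. See also Tenenbaum--Tucsnak \cite{TT} for boundary observation in a rectangle. To our knowledge, even the bound $e^{C(\epsilon)/T}$ for a fixed small ball is new.

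Germain--Moyano--Zhu \cite{GMZ} studied eigenfunctions. They bounded the vanishing order by $C\lambda$ using interpolation polynomials, and proved Theorem \ref{thm4}(b) with $d-3$ replaced by an exponent growing factorially in $d$. They conjectured that the vanishing order is $O(\lambda^{(d-2)/(d-1)})$ for $d\geq5$ and that (b) holds with $\exp(C\epsilon^{3-d})$, and they showed that this would be optimal. Theorem \ref{thm4} gives both conjectured exponents, though not the conjectures without loss. Our lower bounds adapt their dimension count.

We do not determine the correct power of the logarithm in Theorem \ref{thm2} for $d\geq3$. In particular, whether $\log\cC(T,\epsilon)\leq C\epsilon^{2-d}/T$ for large $d$ remains open.

\section{Estimates on spheres and curves}

We always assume $L\geq16$. Let $\cQ_L$ be the set of integer points with all coordinates in $[-L,L]$; the ambient dimension will be clear from the context. For $b\in\Z^d$ put
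$$q(x)=x_1^2+\dots+x_d^2+b\cdot x,\qquad S_b(L,H)=\{m\in\cQ_L:|q(m)|\leq H\}.$$
All estimates are uniform in $b$. The divisor function satisfies \cite[Theorem 317]{HW}
\begin{equation}\label{div}
\max_{v\leq X}\tau(v)=\exp\Big((\log2+o(1))\frac{\log X}{\log\log X}\Big).
\end{equation}

\begin{lem}\label{sphere}
{\rm(a)} If $\Pi\subset\R^d$ is an affine subspace of dimension $i\geq2$, a level set of $q$ contains at most $L^{i-2}\exp(C\log L/\log\log L)$ points of $\Pi\cap\cQ_L$.

{\rm(b)} A level set of $q$ contains at most $L^{d-2}\Phi(L)$ points of $\cQ_L$.
\end{lem}

\begin{proof}
(a) Choose $i$ coordinates that parametrize $\Pi$ and fix $i-2$ of them. In the other two, the points lie on an ellipse. If there are at least five of them, the ellipse has an integer equation with coefficients at most $L^C$. Completing squares gives $X^2+aY^2=v$ with $1\leq a,v\leq L^C$. Counting ideals of norm $v$ and units in $\Q(\sqrt{-a})$, this has at most $6\tau(v)$ solutions. Now use \eqref{div}.

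(b) For $d=2$ this is (a). For $d\geq3$ we fix $d-3$ coordinates and so assume $d=3$. If the points on $\{q=y\}$ are coplanar, use (a). Otherwise four of them determine $b$ and $y$, so $|b|,|y|\leq L^C$. The equation reads $|2m+b|^2=w$ with $w\leq L^C$. Hence the number of points is at most $2+4\sum\tau(w-x^2)$, summed over the integers $x$ with $x^2<w$ in an interval of length $4L$. By van der Corput's inequality \cite{La}, for $1\leq v\leq L^C$ we have
$$\tau(v)\leq C\sum_{r\mid v,\ r\leq L}\tau(r)^C.$$
The congruence $x^2\equiv w\pmod{p^a}$ has at most $4p^{\lfloor a/2\rfloor}$ roots. So the number of points is at most
$$CL\prod_{p\leq L}\Big(1+\sum_{a\geq1}4(a+1)^Cp^{-\lceil a/2\rceil}\Big)\leq L(\log L)^C.\qedhere$$
\end{proof}

The next lemma is needed only for $d=2$. It is a case of \cite[Theorem 15]{HB}, and we repeat the argument to record the dependence on the degree.

\begin{lem}\label{curve}
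Let $f\in\Z[x,y]$ be irreducible over $\C$, of degree $\delta$, with $\deg_xf\geq2$. If $1\leq H\leq L$, then $f$ has at most $(\delta\log L)^CH^{1/2}$ integer zeros with $|x|\leq L$, $|y|\leq H$.
\end{lem}

\begin{proof}
We may assume there are more than $\delta^2$ zeros. They determine $f$ up to a scalar, so by Cramer's rule we may take its coefficients at most $L^{C\delta^3}$. At most $\delta^2$ zeros have $f_x=0$. At any other zero, the integer $f_x$ has fewer than $J=\lceil C\delta^3\log L\rceil$ prime factors. So it is prime to one of the first $J$ primes exceeding $C_1H^{1/2}$, where $C_1$ is chosen below. These primes are at most $CJ^2H^{1/2}$.

Fix such a prime $p$. There are at most $\delta p$ classes modulo $p$ with $f\equiv0$ and $f_x\not\equiv0$. Fix a zero $(x_0,y_0)$ in one of them. By Hensel's lemma, for the zeros in this class $x$ is a power series in $y-y_0\in p\Z$ with coefficients in $\Z_p$. Let $n=\lceil\log L\rceil$ and evaluate the $2n$ monomials $y^a,xy^a$ ($0\leq a<n$) at $2n$ such zeros. The determinant is divisible by $p^{0+1+\dots+(2n-1)}=p^{n(2n-1)}$, and its modulus is at most $(2n)^{2n}H^{n(n-1)}L^n$. It therefore vanishes if $C_1$ is large. Thus the zeros in the class lie on a curve $F_0(y)+xF_1(y)=0$ of degree at most $n$. Since $\deg_xf\geq2$, B\'ezout's theorem shows that there are at most $\delta n$ of them. Now sum over the classes and the primes.
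\end{proof}

\section{Algebraic preliminaries}

A \emph{variety} is an irreducible closed subvariety of $\C^n$ of positive dimension, and a \emph{curve} is a variety of dimension one. We use only $n=d$ and $n=d+1$.

\begin{defi}
For $X\subset\C^n$, let $h_X(s)$ be the dimension of the space of restrictions to $X$ of polynomials of degree at most $s$. A finite set $Z$ is \emph{independent in degree $s$} if $h_Z(s)=\#Z$. For a variety $V$, let $\omega(Z,V)$ be the least degree of a polynomial that vanishes on $Z\cap V$ but not identically on $V$.
\end{defi}

Thus $\omega(Z,V)\leq s$ if and only if $h_{Z\cap V}(s)<h_V(s)$. Multiplying polynomials gives $\omega(Z\cup Z',V)\leq\omega(Z,V)+\omega(Z',V)$. If $V$ is not defined over $\Q$, its integer points lie on a conjugate $V^\sigma\neq V$, which is cut out by polynomials of degree at most $\deg V$. In that case
\begin{equation}\label{conj}
\omega(\cQ_L,V)\leq\deg V.
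\end{equation}

\subsection{Interpolation and Hilbert functions}
We begin with a standard argument on Seshadri constants, see \cite[\S5.1]{Laz}.

\begin{lem}\label{sesh}
Let $Z\subset\C^n$ be finite and let $t\geq1$ be an integer. If $\omega(Z,\Gamma)\leq t$ for every curve $\Gamma$, then $Z$ is independent in degree $nt$.
\end{lem}

\begin{proof}
Let $Y$ be the blow-up of $\mathbb{P}^n$ at $Z$, with total exceptional divisor $\mathsf E$ and hyperplane class $\mathsf H$. By B\'ezout's theorem, $\sum_{z\in Z}\operatorname{mult}_z\Gamma\leq t\deg\Gamma$ for every curve $\Gamma$. Hence $\mathsf N=t\mathsf H-\mathsf E$ is nef, and $n\mathsf N+\mathsf H$ is nef and big. The Kawamata--Viehweg theorem \cite[Theorem 4.3.1]{Laz} gives the vanishing of $H^1$ for
$$K_Y+n\mathsf N+\mathsf H=(nt-n)\mathsf H-\mathsf E.$$
So forms of degree $nt-n$ take arbitrary values on $Z$.
\end{proof}

\begin{lem}\label{hilb}
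Let $V\subset\C^n$ be a variety of dimension $j$ and degree $\delta$.

{\rm(a)} If $j<n$, there is a linear map $\pi:\C^n\to\C^{j+1}$, with integer entries of modulus at most $\delta^2$, such that $\pi(V)$ is a hypersurface of degree $\delta$.

{\rm(b)} For integers $s\geq0$ we have $\binom{s+j}{j}\leq h_V(s)\leq\delta\binom{s+j}{j}$. If $s<\delta$, then $h_V(s)\geq\binom{s+j+1}{j+1}$.

{\rm(c)} If $V$ is a component of the common zero set $X$ of some polynomials of degree at most $t$, where $t\geq1$ is an integer, then $h_V(2nt)\geq\delta t^j$.
\end{lem}

\begin{proof}
We may assume $j<n$. The Chow form of $V$ has degree $\delta$ in each group of variables. So there are linear forms $\ell_1,\dots,\ell_j$, with coefficients in $\{0,\dots,\delta\}$, that have no common zero on the part at infinity of $V$. Then $\pi'=(\ell_1,\dots,\ell_j)$ is finite of degree $\delta$ on $V$. Choose $\ell_{j+1}$, with coefficients in $\{0,\dots,\delta^2\}$, separating the $\delta$ points of one general fibre. The image of $V$ under $\pi=(\pi',\ell_{j+1})$ meets a line in exactly $\delta$ points, which proves (a). The lower bounds in (b) follow by using polynomials in $\pi'$ and in $\pi$. The upper bound is Chardin's theorem \cite{Ch}.

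Part (c) is a form of the bound of Chardin--Philippon \cite{CP}. For general $z\in\C^j$, the fibre $F=V\cap\pi'^{-1}(z)$ consists of $\delta$ points at which $\pi'|_V$ is a local isomorphism, and they lie on no other component of $X$. They are isolated in $X\cap\pi'^{-1}(z)$, which is defined in degree at most $t$. So $\omega(F,\Gamma)\leq t$ for every curve $\Gamma$. Lemma \ref{sesh} gives polynomials $U_1,\dots,U_\delta$ of degree at most $nt$ that are independent on $F$, and hence on all nearby fibres. It follows that the products $U_i\,(\pi')^\alpha$ with $|\alpha|\leq nt$ are independent on $V$. There are $\delta\binom{nt+j}{j}\geq\delta t^j$ of them.
\end{proof}

\subsection{Integer points on varieties}
We quote two results based on Salberger's global determinant method \cite{Sa}.

\begin{lem}[Castryck--Cluckers--Dittmann--Nguyen]\label{ccdn}
If $V\subset\C^n$ is a variety of dimension $j<n$ and degree $\delta$, then
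$$\omega(\cQ_L,V)\leq C\delta^CL^{\delta^{-1/j}}\log L.$$
\end{lem}

For hypersurfaces defined over $\Q$ this is contained in \cite[Proposition 4.2.1]{CCDN}, the affine form of \cite[Theorem 3.1.1]{CCDN}. The general case follows from \eqref{conj} and Lemma \ref{hilb}(a).

\begin{lem}[Vermeulen \cite{Ve}]\label{verm}
Let $V\subset\C^n$ be a variety of dimension $j\geq2$ and degree $\delta\geq4$, defined over $\Q$. If $V$ is not the preimage of a curve under a surjective $\Q$-linear map, then $\#(V\cap\cQ_L)\leq C_{n,\delta,\eta}L^{j-1+\eta}$ for every $\eta>0$.
\end{lem}

\section{High and low degree varieties}

To apply Lemma \ref{sesh} to $S_b(L,H)$ we have to control curves of every degree. We first show that varieties of high degree cause no obstruction, for any set of integer points. The argument follows the scheme used in \cite{BCK} for hypersurfaces: work modulo many small primes, and treat separately the points of high multiplicity. Here multiplicities are replaced by Hilbert functions, so that the bound involves the degree of the equations of $V$ and not the degree of $V$.

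\begin{prop}\label{high}
There is a constant $C_0$ with the following property. Let $V\subset\C^d$ be a variety of degree $\delta>(\log L)^{C_0}$ which is a component of the common zero set of some polynomials of degree at most $t$. Then $\omega(\cQ_L,V)\leq t(\log L)^C$.
\end{prop}

\begin{proof}
Put $j=\dim V$, $Z=V\cap\cQ_L$, $s=2dt$ and $h=h_V(s)$. Then $\delta t^j\leq h\leq2^{ds}$. Call a residue class modulo a prime $p$ \emph{full} if the set $Z'$ of points of $Z$ in it has $h_{Z'}(s)=h$. If the class is not full, then $\omega(Z',V)\leq s$.

Let $R$ be the ring of functions on $Z$ given by integer polynomials. For $z\in Z$ let $\fm_z\subset R$ be the ideal generated by $p$ and the functions $x_i-z_i$. Put
$$\nu=\lceil2s\log_2(2^dL)\rceil,\qquad R_z=R/(\fm_z^\nu+pR).$$

\smallskip\noindent{\em Step 1.} We claim that $\mu:=\dim_{\mathbb F_p}R_z\geq h/2$ if the class of $z$ is full.

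There are $h$ points of $Z$ in the class and $h$ monomials of degree at most $s$ whose evaluation matrix $M$ is nonsingular. We have $|\det M|\leq(hL^s)^h\leq(2^dL)^{sh}$. The finite $p$-group $R/\fm_z^\nu$ is generated by $\mu$ elements, and the elements of $\fm_z^\nu$ are divisible by $p^\nu$ at each of the $h$ points. So $M$ is congruent modulo $p^\nu$ to an integer matrix of rank at most $\mu$. If $\mu<h$, then $p^{\nu(h-\mu)}$ divides $\det M$, and the claim follows from the choice of $\nu$.

\smallskip\noindent{\em Step 2.} Let $r\geq1$, and let $z_1,\dots,z_w\in Z$ lie in full classes modulo $p$. Suppose that some $w\times w$ minor of $(z_i^\alpha)_{i\leq w,\,|\alpha|\leq r}$ is prime to $p$. We claim that
\begin{equation}\label{few}
w\leq C_1(r\log L)^j.
\end{equation}
Choose integer polynomials $U_i$ of degree at most $r$ with $U_i(z_i)\equiv1$ and $U_i(z_l)\equiv0$ modulo $p$ for $l\neq i$. Then $U_i^\nu$ is a unit in $R_{z_i}$ and is zero in $R_{z_l}$ for $l\neq i$. Each $R_{z_i}$ is spanned by polynomials of degree less than $\nu$. So the integer polynomials of degree at most $\nu(r+1)$ map onto $\bigoplus_iR_{z_i}$. Their image in $R$ is a free abelian group of rank at most $h_V(\nu(r+1))$. By Step 1 and Lemma \ref{hilb}(b),
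$$\tfrac12w\,\delta t^j\leq h_V(\nu(r+1))\leq C\delta(tr\log L)^j.$$

\smallskip\noindent{\em Step 3.} Take $r=\lceil C_2(\log L)^d\rceil$ with $C_2>(d+1)!\,C_1$, and take $C_0$ so large that $\delta>r$. By Lemma \ref{hilb}(b), the number $w=h_V(r)\geq r^{j+1}/(j+1)!$ violates \eqref{few}. A nonzero $w\times w$ minor as in Step 2, formed from points of $\cQ_L$, has modulus at most $(wL^r)^w$, and $w\leq(r+1)^d$. So it has fewer than $J=\lceil(\log L)^C\rceil$ prime factors.

Let $\mathcal P$ be the set of the first $J$ primes, and let $Z^*$ be the set of points of $Z$ whose class is full modulo every $p\in\mathcal P$. By Step 2, all $w\times w$ minors formed from $Z^*$ vanish. Thus $h_{Z^*}(r)<h_V(r)$, that is, $\omega(Z^*,V)\leq r$. Every other point of $Z$ lies in a class that is not full modulo some $p\in\mathcal P$. Therefore
$$\omega(Z,V)\leq r+s\sum_{p\in\mathcal P}p^d\leq t(\log L)^C.\qedhere$$
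\end{proof}

We say that a variety has \emph{low degree} if its degree is at most $(\log L)^{C_0}$. This includes $\C^d$ itself.

\begin{corr}\label{reduce}
Let $S\subset\cQ_L\subset\Z^d$ and $D\geq1$. If $\omega(S,V)\leq D$ for every variety $V\subset\C^d$ of low degree, then $S$ is independent in degree $D(\log L)^C$.
\end{corr}

\begin{proof}
Let $t_0=\lceil D\rceil$ and $t_{i+1}=t_i\lceil(\log L)^C\rceil$, with $C$ as in Proposition \ref{high}. By Lemma \ref{sesh} it suffices to show that $\omega(S,\Gamma)\leq t_d$ for every curve $\Gamma$. Suppose this fails for $\Gamma$. Let $X_i$ be the common zero set of all polynomials of degree at most $t_i$ that vanish on $\Gamma$. Let $j_i\geq1$ be the largest dimension of a component of $X_i$ containing $\Gamma$.

Let $V$ be any component of $X_i$ containing $\Gamma$, where $i<d$. By the hypothesis or by Proposition \ref{high}, some polynomial of degree at most $t_{i+1}$ vanishes on $S\cap V$ but not on $V$. It vanishes on $S\cap\Gamma$, hence on $\Gamma$. So $V\not\subset X_{i+1}$. Since $X_{i+1}\subset X_i$, we get $j_{i+1}<j_i$. Then $j_d\leq0$, a contradiction.
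\end{proof}

The shape of $S_b(L,H)$ enters only through the varieties of low degree.

\begin{prop}\label{low}
Fix $A\geq1$. Let $16\leq K\leq L^{d/(d-1)}$ and $L\leq K^A$. Then $S_b(L,L^2/K)$ is independent in degree $\Phi(K)K^{-1/d}L$, where the constant in $\Phi$ may depend on $A$.
\end{prop}

\begin{proof}
Put $H=L^2/K$, $D=K^{-1/d}L$ and $S=S_b(L,H)$. Then
$$D^d=L^{d-2}H,\qquad D\geq H^{1/2}\geq1,\qquad D\geq L^{1-\frac1{d-1}},$$
and $D\geq L^{1-1/d}$ if $H\geq L$. Let $V$ be a variety of dimension $j$ and low degree $\delta$. Since $\log L$ and $\log K$ are comparable, by Corollary \ref{reduce} it suffices to prove $\omega(S,V)\leq\Phi(L)D$. By \eqref{conj} we may assume that $V$ is defined over $\Q$. By the first inequality of Lemma \ref{hilb}(b), it is also enough to prove
\begin{equation}\label{count}
\#(S\cap V)\leq\Phi(L)D^j.
\end{equation}

\smallskip\noindent Case 1: $j=d$, or $j=d-1$ and $q$ is constant on $V$. Lemma \ref{sphere}(b) gives the bounds $(2H+1)L^{d-2}\Phi(L)$ and $L^{d-2}\Phi(L)$ respectively, and \eqref{count} follows. We exclude this case from now on.

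\smallskip\noindent Case 2: $j=1$. If $V$ is a line, then $q$ restricted to its integer points is a quadratic polynomial with leading coefficient at least $1$, so $\#(S\cap V)\leq CH^{1/2}$. If $\delta\geq2$, Lemma \ref{ccdn} gives $\omega(S,V)\leq L^{1/2}(\log L)^C$, which suffices when $d\geq3$ or $H\geq L$.

There remains the case $d=2$, $H<L$, with $q$ nonconstant on $V$. For all sufficiently negative real $y$, the set $V\cap\{q=y\}$ is nonempty and has no real point. So there is $i\in\{1,2\}$ such that, for infinitely many real $y$, it has a point with $x_i\notin\R$. The image of $V$ under $(x_i,q)$ lies on a curve $f=0$, where $f\in\Z[x,y]$ is irreducible over $\C$ of degree at most $2\delta$. The non-real points force $\deg_xf\geq2$. The map $(x_i,q)$ is at most two-to-one, so Lemma \ref{curve} gives \eqref{count}.

\smallskip\noindent Case 3: $2\leq j\leq d-1$. Let $\tilde V=\{(x,q(x)):x\in V\}\subset\C^{d+1}$, of degree $\tilde\delta\leq2\delta$. An open set of real hyperplanes misses the real paraboloid $y=q(x)$. So some real affine subspace of codimension $j$ meets $\tilde V$ in $\tilde\delta$ distinct non-real points. They come in conjugate pairs, and so $\tilde\delta$ is even. We will use that
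\begin{equation}\label{slack}
HL^{j-2}=L^j/K\leq K^{-1/d}D^j\leq L^{-\frac1{Ad}}D^j.
\end{equation}

Suppose first that $\tilde\delta=2$. Then $\tilde V$ spans an affine space of dimension $j+1$ defined over $\Q$. If $q$ is nonconstant on $V$, apply Lemma \ref{sphere}(a) with $i=j$ to each value of $q$. This gives at most $HL^{j-2+o(1)}$ points, and \eqref{count} follows from \eqref{slack}. If $q$ is constant on $V$, then $j\leq d-2$, and Lemma \ref{sphere}(a) with $i=j+1$ gives at most $L^{j-1+o(1)}$ points. This suffices because $D^j\geq L^{j-1+1/(d-1)}$.

Suppose next that $\tilde\delta\geq4$ and $H\leq L$. The lift of $S$ lies in $\cQ_L$. Apply Lemma \ref{ccdn} to $\tilde V$ and substitute $y=q(x)$. Since $4^{-1/j}\leq1-\frac1j\leq1-\frac1{d-1}$, we obtain $\omega(S,V)\leq D(\log L)^C$.

Finally let $\tilde\delta\geq4$ and $H>L$. If $\delta\geq3$, apply Lemma \ref{ccdn} to $V$ and use $3^{-1/j}\leq\frac j{j+1}\leq1-\frac1d$. Otherwise $\tilde\delta=4$. We may assume that $\tilde V$ has a real point. The paraboloid contains no real line, so Lemma \ref{verm} applies to $\tilde V$ and its integer translates. Dividing the range of $y$ into $O(H/L)$ intervals of length $L$, we get at most $C_\eta HL^{j-2+\eta}$ points. Take $\eta=\frac1{Ad}$ and use \eqref{slack}.
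\end{proof}

\section{Proof of the interpolation estimate}

The loss in Theorem \ref{thm1} depends on $K$ and not on $L$. This is what produces the exact power $1/T$ in Theorem \ref{thm2}. We first remove the restriction $L\leq K^A$.

\begin{prop}\label{indep}
If $16\leq K\leq L^{d/(d-1)}$, then $S=S_b(L,L^2/K)$ is independent in degree $\Phi(K)K^{-1/d}L$.
\end{prop}

\begin{proof}
By Proposition \ref{low} we may assume $L>K^A$, where $A=A(d)$ is chosen below. Let $p\in[L/K,2L/K]$ be prime. Write $m\in S$ as $a+ps$ with $a\in\{0,\dots,p-1\}^d$. Then
$$q(a+ps)=q(a)+p^2\big(|s|^2+p^{-1}(2a+b)\cdot s\big).$$
Round $p^{-1}(2a+b)$ to an integer vector $b'$. We see that, for fixed $a$, the vectors $s$ lie in a set
$$\Sigma_{b',y}=\{s\in\cQ_{K+1}:\big||s|^2+b'\cdot s-y\big|\leq CK\},\qquad b'\in\Z^d,\ y\in\R.$$
This family of sets does not depend on $p$. After translation by one of its points, each of them lies in some $S_{b''}(C'K,C'K)$. By Proposition \ref{low} with $A=1$, it is independent in degree $D_0=\Phi(K)K^{1-1/d}$.

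The set $\Sigma_{b',y}$ is determined by the signs of $O(K^d)$ affine functions of $(b',y)\in\R^{d+1}$. So the family has at most $K^C$ distinct members. For each member fix a nonzero maximal minor of $(s^\alpha)_{s\in\Sigma_{b',y},\,|\alpha|\leq D_0}$. The product of these minors has modulus at most $\exp(K^C)$, whereas the product of the primes in $[L/K,2L/K]$ is at least $\exp(cL/K)$. If $A$ is large, we can therefore choose $p$ dividing none of the minors.

Given $m=a+ps\in S$, there is then an integer polynomial $U$ of degree at most $D_0$ which is congruent modulo $p$ to $1$ at $s$, and to $0$ at every $s'\neq s$ with $a+ps'\in S$. Put
$$P_m(x)=U\left(\binom{x_1}p,\dots,\binom{x_d}p\right)\prod_{i=1}^d\big(1-(x_i-a_i)^{p-1}\big).$$
This polynomial is integer-valued. We have $\binom{a_i+ps_i'}{p}\equiv s_i'\pmod p$ for all $s_i'\in\Z$, because $(1+X)^{a_i+ps_i'}=(1+X)^{a_i}(1+X^p)^{s_i'}$ in $\mathbb F_p[[X]]$. Hence $(P_m(m'))_{m,m'\in S}$ is the identity matrix modulo $p$, and so it is nonsingular. Finally $\deg P_m\leq p(D_0+d)\leq\Phi(K)K^{-1/d}L$.
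\end{proof}

Next we show that, for integer points, independence already implies a bound on the size of the interpolating polynomials.

\begin{lem}\label{size}
Let $S,G\subset\Z^d$ both contain $0$. Suppose that $W=S+G\subset\cQ_L$ is independent in degree $D$, where $D\geq1$ is an integer. Then there is a polynomial $P$ of degree at most $2D$ with $P(0)=1$, $P=0$ on $S\setminus\{0\}$, and
$$\log\|P\|_L\leq CD\log\Big(2+\frac LD\Big)\Big(1+\log\frac{\#W}{\#G}\Big).$$
\end{lem}

\begin{proof}
The polynomials $B_\alpha=\prod_i\binom{x_i}{\alpha_i}$ with $|\alpha|\leq D$ are integer-valued and form a basis in degree $D$. They satisfy
$$\|B_\alpha\|_L\leq\prod_i\frac{(L+D)^{\alpha_i}}{\alpha_i!}\leq\beta:=e^{dD}(1+L/D)^D.$$
Put $\Theta=2(\#W)^24^D\beta^2$. Since $\#W\leq(D+1)^d$, we have $\log\Theta\leq CD\log(2+L/D)$. For a complex sequence $(c_m)$ supported on $S$, let
$$\eta=\max_{|\alpha|\leq2D}\Big|\sum_mc_m(m/L)^\alpha\Big|.$$
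By the Hahn--Banach theorem it suffices to prove that
\begin{equation}\label{dual}
|c_0|\leq\Theta^{1+\log(\#W/\#G)}\eta.
\end{equation}
We may assume $c_0\neq0$.

\smallskip\noindent{\em Step 1.} For unimodular numbers $(g_a)_{a\in G}$ put $c'_w=\sum_{a\in G}g_ac_{w-a}$. This sequence is supported on $W$. Translation by $a\in\cQ_L$ increases $\|U\|_L$ by a factor at most $2^{\deg U}$, so
\begin{equation}\label{mom}
\Big|\sum_wc'_wU(w)\Big|\leq\#G\,4^D\eta\,\|U\|_L\qquad\text{if }\deg U\leq2D.
\end{equation}
For $a\in G$, the number $c'_a$ is $g_ac_0$ plus terms that do not involve $g_a$. By Jensen's formula, the mean of $\log|c'_a|$ over all $g$ is at least $\log|c_0|$. So we can fix $g$ with $\prod_{a\in G}|c'_a|\geq|c_0|^{\#G}$.

Order $W=\{w_1,w_2,\dots\}$ so that the numbers $\rho_i=|c'_{w_i}|$ are nonincreasing, and put $\rho_{\#W+1}=0$. Let $\gamma_n=(\rho_1\cdots\rho_n)^{1/n}$. Then $\gamma_{\#G}\geq|c_0|$.

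\smallskip\noindent{\em Step 2.} Let $n\leq\#W$. By independence we can choose $n$ indices $\alpha$ such that $\det(B_\alpha(w_i))_{i\leq n}$ is a nonzero integer. For $\alpha,\alpha'$ among them let
$$M_{\alpha\alpha'}=\sum_{i\leq n}c'_{w_i}B_\alpha(w_i)B_{\alpha'}(w_i).$$
Then $|\det M|\geq\gamma_n^n$. On the other hand, \eqref{mom} gives $|M_{\alpha\alpha'}|\leq\beta^2(\#G\,4^D\eta+\#W\rho_{n+1})$. Since $|\det M|\leq(n\max|M_{\alpha\alpha'}|)^n$, we get
$$\gamma_n\leq\Theta\max(\eta,\rho_{n+1}).$$
Let $n\geq\#G$ be the first index with $\gamma_n\leq\Theta\eta$. It exists because $\rho_{\#W+1}=0$. For $\#G\leq i<n$ we have $\rho_{i+1}\geq\gamma_i/\Theta$, hence $\gamma_{i+1}\geq\Theta^{-1/(i+1)}\gamma_i$. Multiplying these inequalities gives $\gamma_{\#G}\leq\Theta^{\log(n/\#G)}\gamma_n$, and \eqref{dual} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Take $b=2k$, $H=L^2/K$, $S=S_b(L,H)$ and
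$$G=\{a\in\Z^d:|a|_\infty\leq L/K,\ |b\cdot a|\leq H\}.$$
For $m\in S$ and $a\in G$ we have $|q(m+a)|\leq(3d+2)H$. So $W=S+G$ lies in $S_b(L',L'^2/K)$ with $L'=2dL$. By Proposition \ref{indep}, it is independent in degree $D=\lceil\Phi(K)K^{-1/d}L'\rceil$.

On $W$ we have $|w|_\infty\leq2L$ and $|b\cdot w|\leq CKH$. Divide $W$ into $CK^{d+1}$ parts on which each coordinate varies by at most $L/K$ and $b\cdot w$ varies by at most $H$. Two points of the same part differ by an element of $G$, so $\#W\leq CK^{d+1}\#G$. Also $L'/D\leq K$. Lemma \ref{size}, with $L'$ in place of $L$, gives the required polynomial, with $\deg P\leq2D$ and $\log\|P\|_L\leq\log\|P\|_{L'}\leq CD(\log K)^2$.
\end{proof}

\section{Classical observability}

We write $u_0=\sum c_ke^{2\pi ik\cdot x}$, so that $u(t,x)=e^{it\Delta}u_0=\sum c_ke^{2\pi ik\cdot x-4\pi^2i|k|^2t}$.

\subsection{Upper bound}
Interpolation polynomials give an almost biorthogonal family, in the manner of Kahane \cite{Ka}.

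\begin{prop}\label{transfer}
Let $0<\epsilon\leq\frac14$, $0<T\leq1$ and $\Lambda\subset\Z^d$. Let $n\geq C\log\epsilon^{-1}$ be an integer, with $C$ large, and put $L=dn/\epsilon$. Suppose that for each $k\in\Lambda$ there is a polynomial $P_k$ with $\deg P_k\leq n/2$, $\|P_k\|_L\leq e^{n/2}$ and $P_k(0)=1$, which vanishes at every $m\in\cQ_L\setminus\{0\}$ such that
$$k+m\in\Lambda,\qquad\big||k+m|^2-|k|^2\big|\leq n/T.$$
Then every $u_0$ with Fourier support in $\Lambda$ satisfies
$$\|u_0\|_{L^2(\T^d)}^2\leq\frac{e^{2n}}T\int_0^T\|e^{it\Delta}u_0\|_{L^2(\Omega_\epsilon)}^2dt.$$
\end{prop}

\begin{proof}
Let $\psi$ be the $n$-fold convolution of the uniform probability density on the cube of side $1/L$ centred at $0$. Let $\chi$ be the $n$-fold convolution of the uniform probability density on $[0,T/n]$. They are supported in $\Omega_\epsilon$ and $[0,T]$ respectively, and $\|\chi\|_{L^2}^2\leq n/T$. With $\tilde\chi(\sigma)=\int\chi(t)e^{-4\pi^2i\sigma t}dt$ we have
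$$|\hat\psi(m)|\leq\min\Big(1,\frac L{\pi|m|_\infty}\Big)^n,\qquad|\tilde\chi(\sigma)|\leq\min\Big(1,\frac n{2\pi^2T|\sigma|}\Big)^n.$$
For $k\in\Lambda$ define
$$F_k(m)=P_k(m)\hat\psi(m)\tilde\chi(|k+m|^2-|k|^2),\qquad y_k=\sum_mF_k(m)c_{k+m}.$$
Put $\rho(m)=\max(1,|m|_\infty/L)$, so that $|P_k(m)|\leq e^{n/2}\rho(m)^{n/2}$. Then $F_k(0)=1$, and
$$|F_k(m)|\leq e^{n/2}\pi^{-n}\rho(m)^{-n/2}\qquad\text{if }m\neq0,\ k+m\in\Lambda.$$
The sum of the right side over $m$ is at most $CL^d(\sqrt e/\pi)^n\leq\frac12$. By Young's inequality, $\|c\|_{\ell^2}\leq2\|y\|_{\ell^2(\Lambda)}$.

Write $P_k=\sum p_{k,\alpha}(x/L)^\alpha$. For $|\alpha|\leq n/2$ let $\psi_\alpha(x)=\sum_m(m/L)^\alpha\hat\psi(m)e^{-2\pi im\cdot x}$. This is a multiple of $\partial^\alpha\psi$, so it is supported in $\Omega_\epsilon$, and $\|\psi_\alpha\|_{L^\infty}\leq CL^d$. We have
$$y_k=\sum_\alpha p_{k,\alpha}\int\chi(t)e^{4\pi^2i|k|^2t}\,\widehat{\psi_\alpha u(t)}(k)\,dt.$$
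The Cauchy--Schwarz inequality in $\alpha$ and $t$, followed by Parseval's identity in $x$, gives
$$\|y\|_{\ell^2(\Lambda)}^2\leq Ce^nn^dL^{2d}\,\frac nT\int_0^T\|u(t)\|_{L^2(\Omega_\epsilon)}^2dt.$$
Since $n\geq C\log\epsilon^{-1}$, the result follows.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm2}]
Let $\Phi_0$ be the function $\Phi$ of Theorem \ref{thm1}, with its constant fixed and at least $1$. Put
$$K=\big(2d\,\epsilon^{-1}\Phi_0(\epsilon^{-d-1})\big)^d,\qquad n=\lceil\epsilon^2K/T\rceil,\qquad L=dn/\epsilon.$$
For small $\epsilon$ we have $\epsilon^{-d}\leq K\leq\epsilon^{-d-1}$ and $n\geq(\log\epsilon^{-1})^2$. Hence
$$L\geq\epsilon K\geq K^{1-1/d},\qquad L^2/K\geq n/T,\qquad\Phi_0(K)K^{-1/d}L\leq n/2.$$
So Theorem \ref{thm1} provides the polynomials required in Proposition \ref{transfer} with $\Lambda=\Z^d$. We conclude that $\log\cC(T,\epsilon)\leq2n+\log T^{-1}\leq\Phi(\epsilon^{-1})\epsilon^{2-d}/T$.
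\end{proof}

\subsection{Lower bound}
We impose vanishing moments as in \cite{GMZ}, using the frequencies in a shell.

\begin{proof}[Proof of the lower bound in Theorem \ref{thm2}]
Let $c_1=e^{-2}(2\pi\sqrt d+4\pi^2)^{-1}$ and $N=\lfloor c_0\epsilon^{2-d}/T\rfloor$, with $c_0$ small. If $N$ is bounded by a constant, the solution $u=1$ proves the claim. So assume that $N$ is large, and put $L=c_1N/\epsilon$ and $H=c_1N/T$. For small $\epsilon$ we have $H\leq L^2$. By the pigeonhole principle, there is an interval $[y,y+H]$ that contains $|k|^2$ for at least
$$\frac{L^{d-2}H}{2d}\geq\frac{c_1^{d-1}}{2dc_0}N^d>(2N)^d$$
points $k\in\cQ_L$. Choose $(2N)^d+1$ of them. There is a sequence $(c_k)$ supported on these points, with $\|c\|_{\ell^2}=1$, such that $\sum c_kk^\alpha=0$ for all $|\alpha|<2N$.

For $|x|\leq\epsilon$ and $0\leq t\leq T$, the phase $\theta_k=2\pi k\cdot x-4\pi^2(|k|^2-y)t$ is a quadratic polynomial in $k$, and $|\theta_k|\leq N/e^2$. Thus $\sum c_k\theta_k^l=0$ for $l<N$, and Taylor's formula gives
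$$|u(t,x)|=\Big|\sum c_ke^{i\theta_k}\Big|\leq\sum|c_k|\frac{|\theta_k|^N}{N!}\leq(3N)^{d/2}e^{-N}.$$
Therefore $\cC(T,\epsilon)\geq(3N)^{-d}e^{2N}\geq e^N$.
\end{proof}

\subsection{Dimension two}
To get the constant in Theorem \ref{thm3} we need a count of lattice points on arcs. As in \cite{CC}, it uses common divisors in $\Z[i]$.

\begin{lem}\label{arc}
Let $\rho\geq1$. A set of Gaussian integers of the same norm $\nu$, with diameter at most $\rho$, has at most $12\max_{v\leq\rho^2}\tau(v)$ elements.
\end{lem}

\begin{proof}
There are at most $4\tau(v)$ Gaussian integers of norm $v\geq1$, so we may assume $\nu>\rho^2$. Write $\nu$ as a product of norms of Gaussian primes. Each factor is a prime or the square of a prime. Let $\nu'$ be the first partial product exceeding $\rho^2$, and let $\nu''\leq\rho^2$ be the preceding one. Every element of the set has a divisor of norm $\nu'$. Two distinct elements cannot share such a divisor, since their difference has norm less than $\nu'$. So the set has at most $4\tau(\nu')\leq12\tau(\nu'')$ elements.
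\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Put $\ell=\log\epsilon^{-1}/\log\log\epsilon^{-1}$.

\smallskip\noindent{\em Step 1: upper bound.} Fix $\eta>0$, and let $n=\lceil e^{(\log4+\eta)\ell}\rceil$ and $L=2n/\epsilon=\epsilon^{-1-o(1)}$. Let $\Lambda=\{k\in\Z^2:|k|^2=\nu\}$ and $k\in\Lambda$. By Lemma \ref{arc} and \eqref{div}, there are at most $M=e^{(\log4+o(1))\ell}$ points $m\in\cQ_L\setminus\{0\}$ with $k+m\in\Lambda$, uniformly in $\nu$ and $k$. The product over these points,
$$P_k(x)=\prod_m\Big(1-\frac{x_1+ix_2}{m_1+im_2}\Big),$$
has degree at most $M$ and satisfies $\|P_k\|_L\leq(1+2L)^M$. For small $\epsilon$, Proposition \ref{transfer} with $T=1$ shows that every eigenfunction $v$ satisfies
\begin{equation}\label{eig}
\|v\|_{L^2(\T^2)}^2\leq e^{2n}\|v\|_{L^2(\Omega_\epsilon)}^2.
\end{equation}

The set $\mathcal N$ of sums of two squares misses $p-1$ classes modulo $p^2$ for each prime $p\equiv3\pmod4$. Since $\sum1/p$ diverges over these primes, $\mathcal N$ has upper uniform density zero. By the Beurling--Kahane theorem \cite{Ka,KL}, for every $T>0$ there is therefore $C_T$ such that
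$$\sum_{\nu\in\mathcal N}|a_\nu|^2\leq C_T\int_0^T\Big|\sum_{\nu\in\mathcal N}a_\nu e^{-4\pi^2i\nu t}\Big|^2dt$$
for all square-summable $(a_\nu)$. Apply this with $a_\nu=\sum_{|k|^2=\nu}c_ke^{2\pi ik\cdot x}$, integrate over $x\in\Omega_\epsilon$, and use \eqref{eig}. We get $\cC(T,\epsilon)\leq C_Te^{2n}$, and $\eta$ is arbitrary.

\smallskip\noindent{\em Step 2: lower bound.} Let $\nu$ be the product of the first $J$ primes congruent to $1$ modulo $4$, where $J$ is maximal subject to $\nu\leq\epsilon^{-2}$. By the prime number theorem in progressions, $J=(2+o(1))\ell$. The circle $|k|^2=\nu$ has $2N$ lattice points, where $N=2^{J+1}$. Polynomials of degree less than $N$ span a space of dimension $2N-1$ on this circle. So there is a normalized eigenfunction $u_0$ with frequencies on it such that $\sum c_kk^\alpha=0$ for $|\alpha|<N$. On $\Omega_\epsilon$ we have $|k\cdot x|\leq1$, and Taylor's formula gives $|u_0|\leq\sqrt{2N}(2\pi)^N/N!$. Hence $\cC(T,\epsilon)\geq e^N/T$ for small $\epsilon$, and $\log N=(\log4+o(1))\ell$.
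\end{proof}

\subsection{Eigenfunctions}

\begin{proof}[Proof of Theorem \ref{thm4}]
Write $u=\sum_{|k|=\lambda}c_ke^{2\pi ik\cdot x}$.

(a) By translation we may take the point to be $0$. Fix $k$ with $c_k\neq0$, and apply Theorem \ref{thm1} with $L=2\lambda$ and $K=L^{d/(d-1)}$. Then $c_k=\sum_{k'}c_{k'}P(k'-k)$ is a linear combination of derivatives of $u$ at $0$ of order at most $\lambda^{(d-2)/(d-1)}(\log\lambda)^C$. One of these derivatives is nonzero.

(b) Put $n=\lceil\epsilon^{3-d-\eta/2}\rceil$ and $L=dn/\epsilon$. For $|k|=\lambda$ let $S=S_{2k}(L,0)$. If $S$ contains $d$ linearly independent vectors, the equations $2k\cdot m=-|m|^2$ give $\lambda\leq CL^{d+1}$. So for large $\lambda$ the set $S$ lies in a hyperplane $\Pi$, as in the classical argument of Jarn\'ik used in \cite{GMZ}.

Let $V$ be a variety of low degree and dimension $j$, defined over $\Q$. If $V\not\subset\Pi\cap\{q=0\}$, then $\omega(S,V)\leq2$. Otherwise $j\leq d-2$, and $\deg V$ is even, as in Case 3 of Proposition \ref{low}. If $\deg V=2$, Lemma \ref{sphere}(a) gives $\#(S\cap V)\leq L^{j-1+o(1)}$. If $\deg V\geq4$, we use Lemma \ref{ccdn} and $4^{-1/j}\leq1-\frac1{d-2}$. Together with \eqref{conj}, this gives $\omega(S,V)\leq L^{1-\frac1{d-2}+o(1)}$ for all $V$ of low degree.

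Corollary \ref{reduce} and Lemma \ref{size} with $G=\{0\}$ now give a polynomial $P_k$ with $P_k(0)=1$, vanishing on $S\setminus\{0\}$, such that
$$\deg P_k,\ \log\|P_k\|_L\leq L^{1-\frac1{d-2}+o(1)}.$$
For small $\epsilon$ this is at most $n/2$, because $L\geq\epsilon^{2-d-\eta/2}$ and $n=\epsilon L/d$. Apply Proposition \ref{transfer} with $T=1$ and $\Lambda=\{k\in\Z^d:|k|=\lambda\}$, and note that $2n\leq\epsilon^{3-d-\eta}$.
\end{proof}

\end{document}
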